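\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Ct}{\widetilde{C}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dist}{dist}
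\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{\textsc{Galois symmetry of the Hitchin fibration\\ and a homotopical P=W theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the absolute Galois group of $\Q$ acts on the Hitchin fibration of any rank, fibre by fibre and up to $p$-adic homotopy, extending its action on the \'etale cochains of the character variety.
We deduce that, with finite coefficients, the fibration of rank $n$ and degree $d$ depends on $d$ only through $\gcd(n,d)$.
In coprime degree we show that Frobenius has weight $2k$ on the $k$-th perverse cohomology sheaf, so that P=W holds on every Hitchin fibre.
We also show that the equality of the two filtrations is false with torsion coefficients.
\end{abstract}

\section{Introduction and statement of the main results}

Let $C$ be a compact Riemann surface of genus $g\geq 2$ and let $n\geq 1$. We compare two spaces. The first is the Dolbeault space $M=\bigsqcup_{d=0}^{n-1}M_d$, where $M_d$ parametrizes semistable Higgs bundles of rank $n$ and degree $d$ on $C$. The second is the Betti space $X$, the reduced quotient $R/\!/\GL_n$ of
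\[
R=\Big\{(A_1,B_1,\dots,A_g,B_g,\zeta)\in \GL_n^{2g}\times\boldsymbol{\mu}_n \;:\; \prod_i[A_i,B_i]=\zeta\cdot\mathrm{id}\Big\}.
\]
We write $X_d$ for the part where $\zeta=e^{2\pi \sqrt{-1}d/n}$. Non-abelian Hodge theory gives a homeomorphism $\psi\colon M\to X(\C)$ taking $M_d$ to $X_d$, and we identify the two spaces by $\psi$.

Each side has a structure which is not visible on the other. On $M$ there is the Hitchin map
\[
h\colon M\to\cH=\bigoplus_{k=1}^nH^0(C,K_C^{\otimes k}).
\]
The variety $X$ is defined over $\Q$, so $\Gal(\Qb/\Q)$ acts on its \'etale cochains. We show that the second structure is a symmetry of the first. Let $S$ be the sphere of directions in $\cH$ (Section~\ref{sec:notation}). Sheaves on $\cH$ are taken in the classical topology.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Let $\Xb$ be a projective compactification of $X$ over $\Q$ and let $K\subset S$ be compact. Let $D_K\subset \Xb(\C)$ be the set of limits of sequences which go to infinity in $X(\C)$ and whose Hitchin directions approach $K$. Then $D_K$ is a closed algebraic subvariety defined over $\Q$. The cochain algebra of $h^{-1}(K)$ is the colimit, over all $\Xb$, of the cochain algebras of the punctured tubular neighbourhoods of $D_K$.
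\item The group $\Gal(\Qb/\Q)$ acts on $Rh_*\Z/m$ by automorphisms of sheaves of $E_\infty$-algebras on $\cH$, compatibly for all $m\geq1$. The action is continuous on the cohomology of each stalk. On global sections it is the usual action on $R\Gamma(X_{\Qb},\Z/m)$.
\end{enumerate}
\end{theorem}

The $E_\infty$-algebra of $\overline{\F}_p$-cochains determines the $p$-profinite homotopy type \cite{Man}, \cite[\S2.6]{DAG}. Thus the Galois group acts on the $p$-completion of every Hitchin fibre, however singular or non-reduced its spectral curve is, and the action commutes with specialization. The curve $C$ need not be defined over a number field. The theorem also holds for reductive groups on smooth projective varieties of any dimension (Proposition~\ref{prop:general}).

Write $h_d=h|_{M_d}$. Since the Galois group permutes the $X_d$, we obtain:

\begin{corollary}\label{cor:chi}
If $\gcd(n,d)=\gcd(n,d')$, then $Rh_{d*}\Z/m\simeq Rh_{d'*}\Z/m$ as sheaves of $E_\infty$-algebras on $\cH$, for every $m$. In particular, for every $a\in\cH$ the fibres $h_d^{-1}(a)$ and $h_{d'}^{-1}(a)$ have isomorphic integral cohomology groups, and the same $p$-profinite homotopy type for every prime $p$.
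\end{corollary}

The second main result computes the weights of the action. Put $N=\dim\cH$. When $\gcd(n,d)=1$, let $\cP_k$ be the perverse cohomology sheaf of $Rh_{d*}\Q$ in degree $k+N$. Let $P$ be the corresponding perverse filtration on the cohomology of the fibres. Fix a prime $\ell$, with cyclotomic character $\chi$, and a primitive $n$-th root of unity $\zeta_n$.

\begin{theorem}\label{thm:weights}
Let $\gcd(n,d)=1$.
\begin{enumerate}
\item For almost all primes of $\Q(\zeta_n)$, geometric Frobenius acts on $\cP_k\otimes\Q_\ell$ with eigenvalues of weight $2k$. For every $a\in\cH$, the filtration $W$ by Frobenius weights on $H^*(h_d^{-1}(a))$ is defined over $\Q$, and
\[
P_kH^*(h_d^{-1}(a),\Q)=W_{2k}H^*(h_d^{-1}(a),\Q)=W_{2k+1}H^*(h_d^{-1}(a),\Q).
\]
\item An open subgroup of the Galois group acts on $H^k(h_d^{-1}(a),\Z_\ell)$ by $\chi^{-k}$, for all $k$ and all $a$ with smooth spectral curve.
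\end{enumerate}
\end{theorem}

By part 2, for $q$ in an open subgroup of $\Z_\ell^\times$, multiplication by $q$ on the smooth fibres extends across all singular fibres after $\ell$-completion. One might hope to state an integral P=W theorem as an equality of filtrations instead. This is not possible.

\begin{theorem}\label{thm:torsion}
Let $\gcd(n,d)=1$ and let $p$ be a prime dividing $n$. Some class in $P_1H^2(M_d,\F_p)$ extends to no compactification of $X_d$. Hence $P_1\neq W_2$ for the weight filtration with $\F_p$-coefficients of \cite{GS}.
\end{theorem}

Let us place these results in context. For $a=0$, the equality in Theorem~\ref{thm:weights} is the P=W conjecture of de~Cataldo, Hausel and Migliorini \cite{dCHM}. It was proved in \cite{MS,HMMS,MSY}, and extended to reductive groups on punctured curves by Su \cite{Su}. We do not use those proofs. They identify two filtrations on the cohomology of the total space, whereas here the weights exist locally on the Hitchin base.

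The Geometric P=W conjecture of Katzarkov, Noll, Pandit and Simpson \cite{KNPS} was proposed as a geometric reason for P=W. It identifies the Hitchin map at infinity with the map to the dual boundary complex of $X$. Eper and Szab\'o \cite{ES} treated the rank three $\widetilde E_6$ case, and Huang and Su \cite{HS1,HS2} have recently proved it in great generality. However, it accounts only for the top weight, and does not imply P=W in the other weights \cite[Remark~6.2.11]{MMS}. Theorem~\ref{thm:main} is a statement about spaces which does account for all weights, and it holds with all finite coefficients.

Independence of the degree was known for the Hitchin direct image with rational coefficients \cite{MS2,KK}. It was also known for the rational cohomology ring of the total space with its perverse filtration \cite{dCMSZ}. Corollary~\ref{cor:chi} is local and multiplicative, includes the primes dividing $n$, and allows singular moduli spaces. Some completion is necessary, since Shen and Zhang \cite{SZ} have shown that the homotopy type of $M_d$ can depend on $d$.

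Our analytic input is that the growth rates of the regular functions along a divergent sequence determine its Hitchin direction. This is due to Huang and Su \cite[Theorem~B(1)]{HS1}, with a rank two predecessor in \cite{DDW}. We need it in all degrees and for functions with \emph{rational} coefficients, so we include a proof. It follows their strategy of measuring parallel transport on fine graphs. The main new observation is that the Hitchin direction is then continuous for the $\Q$-Zariski topology at infinity. The weights are computed from a freeness argument in the style of Ng\^o \cite{Ngo} and the Hodge--Riemann relations. Compactifying by valuations of a countable field goes back to Morgan and Shalen \cite{MoSh}, and Galois symmetry in homotopy theory to Sullivan \cite{Sul}.

Section~\ref{sec:prep} fixes notation. Section~\ref{sec:betti} describes the Betti space at infinity, and Section~\ref{sec:analysis} contains the analysis. Theorems~\ref{thm:main}, \ref{thm:weights} and~\ref{thm:torsion} are proved in Sections~\ref{sec:galois}, \ref{sec:weights} and~\ref{sec:torsion} respectively.

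\section{Preparatory material}\label{sec:prep}

\subsection{The Hitchin fibration}\label{sec:notation}

We fix an embedding $\Qb\subset\C$. The map $h$ records the coefficients $a=(a_k)$ of the characteristic polynomial of the Higgs field. Give $C$ its hyperbolic metric and put
\[
t\cdot a=(t^ka_k)_k,\qquad \|a\|=\max_k\sup_C|a_k|^{1/k},\qquad S=\{\|a\|=1\}.
\]
The \emph{direction} of $a\neq0$ is $[a]=\|a\|^{-1}\cdot a\in S$. The map $h$ is proper, and it is equivariant for the action of $\R_{>0}$ which rescales the Higgs field. For these facts and for $\psi$ see \cite{Hit,Cor,Sim94}.

\subsection{Harmonic metrics}

Let $\cN$ be the space of Hermitian norms on $\C^n$. For $\eta,\eta'\in\cN$, let $\beta(\eta,\eta')\in\R^n$ be the decreasing list of logarithms of the singular values of $\mathrm{id}\colon(\C^n,\eta')\to(\C^n,\eta)$. With the distance $\dist=|\beta|$, the space $\cN$ is a Hadamard manifold. For $b\in\R^n$ write $s_kb=b_1+\dots+b_k$. Thus $s_k\beta$ is the logarithm of the operator norm of $\wedge^k\mathrm{id}$.

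Represent $x\in X(\C)$ by a semisimple $\rho\in R(\C)$. Roots of unity act trivially on $\cN$, so $\rho$ defines an action of $\pi=\pi_1(C)$ on $\cN$. Let $\Ct$ be the universal cover of $C$. There is an equivariant harmonic map $u\colon\Ct\to\cN$, and it minimizes energy among equivariant Lipschitz maps. The trivial connection on $\Ct\times\C^n$ splits as $\nabla^u+\theta+\theta^*$, where $\nabla^u$ is unitary for $u$ and $\theta$ is the Higgs field of $x$.

For $v\in TC$ let $\mu^x(v)\in\R^n$ be the decreasing list of eigenvalues of $\theta(v)+\theta(v)^*$. Then $|du(v)|=|\mu^x(v)|$. Differentiating the norm of a flat section of $\wedge^k\C^n$ along a path $c\colon[0,1]\to\Ct$ gives
\begin{equation}\label{eq:gronwall}
s_k\,\beta\big(u(c(0)),u(c(1))\big)\leq s_k\int_0^1\mu^x(\dot c)\,dt .
\end{equation}

For $a\in\cH$ let $\lambda_1(v),\dots,\lambda_n(v)$ be the roots of $\lambda^n+\sum_k a_k(v)\lambda^{n-k}$. Let $\mu^a(v)$ be the decreasing list of the numbers $2\operatorname{Re}\lambda_j(v)$. The continuous function $\mu^a$ determines $a$. Indeed, the coefficient of $e^{\sqrt{-1}k\vartheta}$ in $\sum_j\mu^a_j(e^{\sqrt{-1}\vartheta}v)^k$ is $\sum_j\lambda_j(v)^k$. We write $\|\cdot\|_2$ for the $L^2$ norm on the unit tangent bundle $UC$. The energy of $u$ is a fixed multiple of $\|\mu^x\|_2^2$.

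\subsection{Sheaves of algebras}

Cochain complexes $R\Gamma(-,\Lambda)$ with coefficients in a commutative ring $\Lambda$ are regarded as $E_\infty$-algebras. Limits, colimits and group actions are meant in the corresponding $\infty$-category. We use two formal facts.
\begin{enumerate}
\item A sheaf on a compact Hausdorff space is determined, functorially, by its sections over compact subsets \cite[Corollary~7.3.4.10]{HTT}.
\item Let $i\colon\{0\}\to\cH$ and $j\colon\cH\setminus\{0\}\to\cH$ be the inclusions. A sheaf $\cK$ on $\cH$ is determined, functorially, by $j^*\cK$, $i^*\cK$ and the map $i^*\cK\to i^*Rj_*j^*\cK$.
\end{enumerate}

\section{Description of the Betti moduli space at infinity}\label{sec:betti}

In this section $X$ may be any reduced affine scheme of finite type over $\Q$.

\subsection{The Zariski--Riemann boundary}

A \emph{compactification} is a reduced projective $\Q$-scheme $\Xb$ containing $X$ as a dense open subscheme. Its boundary is $D=\Xb\setminus X$. Compactifications form a countable cofiltered system. Hence
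\[
\widehat X=\varprojlim \Xb(\C)
\]
is compact and metrizable, and it contains $X(\C)$ as a dense open subset. The projections $p_{\Xb}\colon\widehat X\to\Xb(\C)$ are surjective. Put $\partial X=\widehat X\setminus X(\C)$.

Besides its classical topology, $\partial X$ has a coarser \emph{Zariski topology}. It is generated by the sets $p_{\Xb}^{-1}(U(\C))$, where $U\subset D$ is an open subscheme \emph{over $\Q$}.

\begin{lemma}\label{lem:closed}
If $Z\subset\partial X$ is Zariski closed, then $p_{\Xb}(Z)$ is the set of complex points of a closed $\Q$-subscheme of $D$.
\end{lemma}

\begin{proof}
Write $Z$ as a filtered intersection of sets $p_{\Xb_\alpha}^{-1}(Z_\alpha(\C))$, where $\Xb_\alpha$ dominates $\Xb$ and $Z_\alpha$ is a closed $\Q$-subscheme of its boundary. By compactness, $p_{\Xb}(Z)$ is the intersection of the images of the sets $Z_\alpha(\C)$. The image of each $Z_\alpha$ in $D$ is closed by properness.
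\end{proof}

\subsection{Growth rates}

Choose generators $t_0=1,t_1,\dots,t_m$ of $\Q[X]$ and put $\operatorname{ht}=\log(1+\sum_j|t_j|)$. This function tends to infinity at $\partial X$.

\begin{lemma}\label{lem:growth}
For $F\in\Q[X]$ and $\xi\in\partial X$, the limit
\[
\nu_\xi(F)=\lim_{x\to\xi}\frac{\log|F(x)|}{\operatorname{ht}(x)}\in[-\infty,\infty)
\]
exists. The function $\xi\mapsto\nu_\xi(F)$ is Zariski continuous.
\end{lemma}

\begin{proof}
The quotient is bounded above, since $F$ is a polynomial in the $t_j$. Let $r=e/f$ be rational, with $f>0$. If $e\geq0$, choose $\Xb$ on which the morphism
\[
[F^f:t_0^e:\dots:t_m^e]\colon X\to\mathbb{P}^{m+1}
\]
extends. Let $U_+\subset D$ be the locus where the first coordinate is nonzero, and $U_-$ the locus where some other coordinate is nonzero. These open $\Q$-subschemes cover $D$. The lower limit of $\log|F|/\operatorname{ht}$ is at least $r$ at points over $U_+$, and its upper limit is at most $r$ at points over $U_-$. If $e<0$, the morphism $[F^ft_0^{-e}:\dots:F^ft_m^{-e}:1]$ gives a cover with the same properties.

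As $r$ is arbitrary, the limit exists. If $\nu_\xi(F)<r$, then $\xi$ lies over $U_-$, so $\nu(F)\leq r$ on a Zariski neighbourhood of $\xi$. The case $\nu_\xi(F)>r$ is symmetric.
\end{proof}

\subsection{Tubes and their weights}

Let $i\colon Z\to\Xb$ be a closed $\Q$-subscheme of $D$, and let $j\colon X\to\Xb$ be the inclusion. The cochains of the punctured tubular neighbourhood of $Z$ are
\[
T(\Xb,Z;\Lambda)=\colim_{O\supset Z(\C)}R\Gamma(O\cap X(\C),\Lambda)=R\Gamma(Z(\C),i^*Rj_*\Lambda),
\]
where $O$ runs over the open neighbourhoods of $Z(\C)$. For $\Lambda=\Z/m$, the comparison theorem \cite[Expos\'e~XVI, 4.1]{SGA4} gives
\begin{equation}\label{eq:artin}
T(\Xb,Z;\Lambda)\simeq R\Gamma\big((Z_{\Qb})_{\text{\'et}},\,i^*Rj_*\Lambda\big).
\end{equation}
This equivalence is built from pull-back and base change maps. It is therefore multiplicative, and natural in $(\Xb,Z)$ and $\Lambda$. So $T(\Xb,Z;\Z/m)$ carries a natural Galois action, which is continuous on cohomology. The restriction map from $R\Gamma(X_{\Qb},\Z/m)$ is equivariant.

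The next lemma is standard; compare \cite{Del,DH}.

\begin{lemma}\label{lem:tube}
Let $X$ be smooth. Then $H^q(T(\Xb,Z;\Q))$ has a filtration $W$ by $\Q$-subspaces, with weights in $[0,2q]$, such that for almost all primes Frobenius has weight $w$ on $\Gr^W_w\otimes\Q_\ell$. An open subgroup acts on $\Gr^W_{2q}H^q\otimes\Q_\ell$ by $\chi^{-q}$. The same holds for $H^q(X(\C),\Q)$.
\end{lemma}

\begin{proof}
Blowing up inside $D$ and replacing $Z$ by its preimage does not change $T$. So, after a finite extension of $\Q$, we may assume that $\Xb$ is smooth, that $D$ has strict normal crossings, and that $Z$ is a union of components of $D$.

Take the Mayer--Vietoris resolution of $i^*Rj_*\Lambda$ for the components of $Z$. Filter its $s$-th term by the truncations $\tau_{\leq r}$, and filter the total complex by $r-s$. This construction is the same for $\Lambda=\Q$ in the classical topology and for $\Lambda=\Q_\ell$ in the \'etale topology. The graded pieces of the induced filtration on $H^q$ are subquotients of sums of groups $H^t(Y)(-r)$, where $Y$ is a smooth projective stratum and $t+r+s=q$. By the Weil conjectures such a group has weight $t+2r=q+r-s$. This is at most $2q$, with equality only if $t=s=0$. For $H^q(X(\C))$, use the filtration $\tau_{\leq r}Rj_*\Lambda$ on $\Xb$.
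\end{proof}

\section{Asymptotic analysis of the non-abelian Hodge correspondence}\label{sec:analysis}

Throughout this section $x_i\in X(\C)$, and $\epsilon_i>0$ tends to $0$. We prove the following form of \cite[Theorem~B(1)]{HS1}.

\begin{prop}\label{prop:tropical}
Suppose that $\nu(F)=\lim\epsilon_i\log|F(x_i)|\in[-\infty,\infty)$ exists for every $F\in\Q[X]$. Then $\epsilon_i\cdot h(x_i)$ converges to a point $a(\nu)\in\cH$ which depends only on $\nu$. If $a(\nu)=0$, then $\nu\leq0$.
\end{prop}

\subsection{Uniform decoupling}

The first step is a variant of the estimates of \cite{Sim90,Moc}.

\begin{lemma}\label{lem:decoupling}
If $\epsilon_i\cdot h(x_i)\to a$, then $\epsilon_i\mu^{x_i}\to\mu^a$ uniformly on $UC$.
\end{lemma}

\begin{proof}
Write $\theta=f\,dz$ in a coordinate disc. Let $|f|$ be the Hilbert--Schmidt norm, and let $\sigma$ be the sum of the squared moduli of the eigenvalues of $f$. Hitchin's equation and Henrici's inequality \cite{Hen} give, with $c=c(n)>0$,
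\[
\partial_z\partial_{\bar z}\log|f|^2\geq\frac{|[f,f^*]|^2}{|f|^2}\geq c\,\frac{(|f|^2-\sigma)^2}{|f|^2}.
\]
Fix $r,\delta>0$ and put $B=(1+\delta)\sup_{|z|\leq r}\sigma$. Where $|f|^2>B$, we get $\partial_z\partial_{\bar z}\log|f|^2\geq\kappa|f|^2$ with $\kappa=c\delta^2/(1+\delta)^2$. The function $\varrho=2r^2\kappa^{-1}(r^2-|z|^2)^{-2}$ satisfies $\partial_z\partial_{\bar z}\log\varrho=\kappa\varrho$. At a maximum of $|f|^2/\varrho$ on $|z|<r$ we therefore have $|f|^2\leq B$ or $|f|^2\leq\varrho$. Since $\varrho$ is smallest at $0$,
\[
|f(0)|^2\leq\max\{B,\ 2/(\kappa r^2)\}.
\]

Apply this to $x_i$, with discs centred at all points of $C$. The functions $\epsilon_i^2\sigma_i$ converge uniformly to a continuous function. Letting $i\to\infty$ and then $r,\delta\to0$ shows that $\epsilon_i^2(|f_i|^2-\sigma_i)\to0$ uniformly. In an orthonormal basis in which $f_i$ is triangular, $|f_i|^2-\sigma_i$ is the squared norm of the off-diagonal part. The lemma follows.
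\end{proof}

\subsection{Parallel transport along a graph}

A \emph{graph} is a $\pi$-invariant set $V\subset\Ct$ with finitely many orbits, together with a finite set $E$ of piecewise smooth paths with endpoints in $V$. Let $b=(b_c)\in(\R^n)^E$ and $t\geq0$. An equivariant map $f\colon V\to\cN$ is \emph{$(b,t)$-bounded} if
\[
s_k\,\beta\big(f(c(0)),f(c(1))\big)\leq s_kb_c+t\qquad\text{for all } c\in E,\ 1\leq k\leq n.
\]

\begin{lemma}\label{lem:git}
For each graph there are finitely many $F_j\in\Q[X]$, linear forms $l_j$ on $(\R^n)^E$, and a constant $\kappa\geq0$ with the following properties, for every $\rho\in R(\C)$ with image $x\in X(\C)$.
\begin{enumerate}
\item If a $(b,0)$-bounded map exists, then $\log|F_j(x)|\leq l_j(b)+\kappa$ for all $j$.
\item If $\log|F_j(x)|\leq l_j(b)+t$ for all $j$, then a $(b,t+\kappa)$-bounded map exists.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_m$ represent $V/\pi$. After translation, $c\in E$ runs from some $y_{c_-}$ to some $\gamma_cy_{c_+}$. Write $\gamma_c$ as a word in the generators, so that $\rho(\gamma_c)$ is defined. An equivariant map is given by a tuple $(g_1,\dots,g_m)\in\GL_n(\C)^m$, with $f(y_e)=|g_e^{-1}\cdot|$. Then
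\[
s_k\,\beta\big(f(c(0)),f(c(1))\big)=\log\big\|\wedge^k\big(g_{c_-}^{-1}\rho(\gamma_c)g_{c_+}\big)\big\|.
\]
Accordingly, let $\GL_n^m$ act on $\mathcal W=\bigoplus_{c,k}\operatorname{End}(\wedge^k\Q^n)$, and put $w(\rho)=(\wedge^k\rho(\gamma_c))_{c,k}\in\mathcal W_\C$.

The ring of invariants has nonconstant generators $I_j$, defined over $\Q$ and homogeneous in each summand, say of degree $m_{j,c,k}$ in the summand $(c,k)$. Put
\[
F_j=I_j(w(\rho))\in\Q[X],\qquad l_j(b)=\sum_{c,k}m_{j,c,k}\,s_kb_c .
\]
Let $w'$ be obtained from $w(\rho)$ by multiplying its component $(c,k)$ by $e^{-s_kb_c}$. Then $I_j(w')=e^{-l_j(b)}F_j(x)$. Part 1 follows because $I_j$ is bounded on bounded sets. Part 2 follows from the inequality
\[
\inf_{g}\|g w'\|\leq\mathrm{const}\cdot\max_j|I_j(w')|^{1/\deg I_j}.
\]
This holds by homogeneity and \cite{KN}: every orbit closure meets the closed cone of minimal vectors, and on that cone the $I_j$ have no common zero except $0$.
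\end{proof}

Fix such $F_j$ and $l_j$ for each graph. For $a\in\cH$ put $b^a_c=\int_0^1\mu^a(\dot c)\,dt$. We say that $a$ \emph{controls} a function $\nu$ on $\Q[X]$ if $\nu(F_j)\leq l_j(b^a)$ for all graphs and all $j$.

\subsection{Comparison of energies}

\begin{lemma}\label{lem:energy}
Suppose that $\epsilon_i\cdot h(x_i)\to a$, and put $\nu(F)=\limsup\epsilon_i\log|F(x_i)|$. Then $a$ controls $\nu$. If $a'$ also controls $\nu$, then
\[
\|\mu^a\|_2\leq\big\|\tfrac12(\mu^a+\mu^{a'})\big\|_2 .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:gronwall}, Lemma~\ref{lem:decoupling} and Lemma~\ref{lem:git}(1).

For the second, put $\phi=|\frac12(\mu^a+\mu^{a'})|$. This is a continuous, even, positively homogeneous function on $TC$. Let $\dist_\phi$ be the pseudometric on $\Ct$ obtained by minimizing $\int\phi(\dot c)\,dt$ over paths $c$. It is at most $L$ times the hyperbolic distance, where $L=\max_{UC}\phi$. We will construct a competitor for the harmonic map of $x_i$.

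\emph{Step 1: a coarse map.} Fix $0<\delta<1/16$ and a $\pi$-invariant $\delta$-dense set $V$ with finitely many orbits. For each orbit of pairs of points of $V$ at hyperbolic distance at most $3$, choose a path between them of $\phi$-length at most $\dist_\phi+\delta$. Let $E$ consist of these paths and their reverses, and put $b=\frac12(b^a+b^{a'})$.

The $l_j$ are linear, so $\nu(F_j)\leq l_j(b)$. By Lemma~\ref{lem:git}(2), for large $i$ there is a $(b/\epsilon_i,\delta/\epsilon_i)$-bounded map $f$ for the representation $x_i$. For $c\in E$ write $\beta=\epsilon_i\beta(f(c(0)),f(c(1)))$. Then $s_k\beta\leq s_kb_c+\delta$ for all $k$, and the reversed path gives $s_n\beta\geq s_nb_c-\delta$. Summation by parts yields
\[
|\beta|^2=\sum_{k<n}(\beta_k-\beta_{k+1})s_k\beta+\beta_ns_n\beta\leq\langle\beta,b_c\rangle+3\delta|\beta| .
\]
Hence $|\beta|\leq|b_c|+3\delta\leq\int\phi(\dot c)\,dt+3\delta$. Extend $f$ to $\Ct$ by a measurable equivariant choice of a nearest point of $V$. With $\delta'=(4+2L)\delta$, we obtain
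\begin{equation}\label{eq:coarse}
\epsilon_i\dist(f(y),f(y'))\leq\dist_\phi(y,y')+\delta'
\end{equation}
whenever $y,y'$ are at hyperbolic distance at most $1$.

\emph{Step 2: smoothing.} Let $r=\sqrt\delta$, and let $\mathfrak m_y$ be the uniform probability measure on the ball $B(y,r)$. Define $w(y)\in\cN$ as the barycentre of $f_*\mathfrak m_y$. The map $w$ is equivariant.

Let $v$ be a unit vector at $y$, and let $T_s$ be translation by $s\in(0,r]$ along the geodesic tangent to $v$. The barycentre is $1$-Lipschitz for the Wasserstein distance $W_1$ \cite[Theorem~6.3]{Stu}. By Kantorovich duality,
\[
\epsilon_i\dist(w(y),w(T_sy))\leq\sup_\varphi\int\varphi\circ f\;d(\mathfrak m_{T_sy}-\mathfrak m_y),
\]
where $\varphi$ runs over the functions on $\cN$ which are $1$-Lipschitz for $\epsilon_i\dist$. Given $\varphi$, put
\[
G(z)=\inf_{z'\in B(y,1/2)}\big(\varphi(f(z'))+\dist_\phi(z',z)\big).
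\]
Then $G$ is $1$-Lipschitz for $\dist_\phi$. By \eqref{eq:coarse}, $G\leq\varphi\circ f\leq G+\delta'$ on $B(y,1/2)$. Also $\mathfrak m_{T_sy}=T_{s*}\mathfrak m_y$, and $\mathfrak m_{T_sy}-\mathfrak m_y$ has total variation $O(s/r)$. The integral is therefore at most
\[
\sup_{z\in B(y,r)}\dist_\phi(z,T_sz)+O(\delta's/r).
\]
The velocity of the path $t\mapsto T_tz$, $0\leq t\leq s$, stays within $O(r)$ of $v$. By uniform continuity of $\phi$, the last expression is at most $s(\phi(v)+e(\delta))$, where $e(\delta)\to0$ as $\delta\to0$, independently of $v$ and $i$.

Thus $w$ is Lipschitz, and $\epsilon_i|dw(v)|\leq\phi(v)+e(\delta)$ almost everywhere on $UC$. Since the harmonic map minimizes energy, $\epsilon_i\|\mu^{x_i}\|_2\leq\|\phi+e(\delta)\|_2$. Let $i\to\infty$, using Lemma~\ref{lem:decoupling}, and then let $\delta\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tropical}}

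Suppose first that $\epsilon_i\|h(x_i)\|\to\infty$ along a subsequence. Put $\epsilon_i'=1/\|h(x_i)\|$, and pass to a further subsequence on which $\epsilon'_i\cdot h(x_i)\to a\in S$. Since $\epsilon_i'/\epsilon_i\to0$, the function $\limsup\epsilon_i'\log|F(x_i)|$ is nonpositive. So it is controlled by $0$. Lemma~\ref{lem:energy} gives $\|\mu^a\|_2\leq\frac12\|\mu^a\|_2$, whence $a=0$, a contradiction. Therefore $\epsilon_i\cdot h(x_i)$ is bounded.

Let $a$ and $a'$ be subsequential limits for two sequences, possibly equal, with the same $\nu$. Both points control $\nu$. By Lemma~\ref{lem:energy}, both $\|\mu^a\|_2$ and $\|\mu^{a'}\|_2$ are at most $\|\frac12(\mu^a+\mu^{a'})\|_2$. The parallelogram law gives $\mu^a=\mu^{a'}$, so $a=a'$.

Finally, suppose that $a(\nu)=0$. Write the monodromy matrices in a frame which is orthonormal for the harmonic metric at a base point. By \eqref{eq:gronwall} and Lemma~\ref{lem:decoupling}, the generators and their inverses have norm $e^{o(1/\epsilon_i)}$. Hence $\nu\leq0$. \qed

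\section{Construction of the Galois action}\label{sec:galois}

\subsection{The Hitchin direction is Zariski continuous}

\begin{prop}\label{prop:zariski}
The map $x\mapsto[h(x)]$ extends to a continuous map $\tau\colon\widehat X\setminus h^{-1}(0)\to S$. The restriction of $\tau$ to $\partial X$ is Zariski continuous.
\end{prop}

\begin{proof}
Let $x_i\to\xi\in\partial X$ and put $\epsilon_i=1/\operatorname{ht}(x_i)$. By Lemma~\ref{lem:growth} and Proposition~\ref{prop:tropical}, $\epsilon_i\cdot h(x_i)\to a(\nu_\xi)$. This point is nonzero, since $\nu_\xi(t_j)=1$ for some $j$. So $[h(x)]$ has the limit $[a(\nu_\xi)]$ at $\xi$. As $X(\C)$ is dense, these limits define a continuous extension.

Let $\mathcal L$ be the image of $\xi\mapsto\nu_\xi$ in the Hausdorff space $[-\infty,\infty]^{\Q[X]}$. The map $\partial X\to\mathcal L$ is Zariski continuous by Lemma~\ref{lem:growth}. Hence it is classically continuous, and by compactness it is a quotient map for the classical topology. The map $\tau|_{\partial X}$ is classically continuous and factors through $\mathcal L$. So the induced map $\mathcal L\to S$ is continuous, and the composite $\partial X\to\mathcal L\to S$ is Zariski continuous.
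\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For compact $K\subset S$ put $Z_K=\partial X\cap\tau^{-1}(K)$. Then $D_K=p_{\Xb}(Z_K)$. By Proposition~\ref{prop:zariski} and Lemma~\ref{lem:closed}, it is a closed subvariety defined over $\Q$.

Let $\Lambda$ be any commutative ring, and consider
\[
\mathcal G(K)=\colim_{O\supset Z_K}R\Gamma(O\cap X(\C),\Lambda),
\]
where $O$ runs over the neighbourhoods of the compact set $Z_K$ in $\widehat X$. We compute $\mathcal G(K)$ with two fundamental systems of neighbourhoods.

The first consists of the sets $\{\tau\in U,\ \|h\|>t\}$, where $U\subset S$ is an open neighbourhood of $K$ and $t>0$. Here $\|h\|$ is extended by $\infty$ on $\partial X$, which is continuous because $h$ is proper. Rescaling the Higgs field identifies the intersection of such a set with $X(\C)$ with $h^{-1}(U)\times(t,\infty)$. Hence $\mathcal G(K)\simeq R\Gamma(h^{-1}(K),\Lambda)$.

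The second consists of the preimages of the neighbourhoods of $D_K(\C)$ in the various $\Xb(\C)$. It gives
\begin{equation}\label{eq:key}
R\Gamma(h^{-1}(K),\Lambda)\simeq\colim_{\Xb}T(\Xb,D_K;\Lambda).
\end{equation}
This equivalence is multiplicative and natural in $K$ and $\Lambda$. It is compatible with the restriction maps from $R\Gamma(X(\C),\Lambda)$. This proves part 1.

Now let $\Lambda=\Z/m$ and $\cK=Rh_*\Lambda$. By \eqref{eq:artin}, the Galois group acts on the right side of \eqref{eq:key}, naturally in $K$ and continuously on cohomology. The left side is $R\Gamma(K,\cK|_S)$. So the Galois group acts on the sheaf of algebras $\cK|_S$, and the restriction map
\begin{equation}\label{eq:glue}
R\Gamma(X(\C),\Lambda)\longrightarrow R\Gamma(S,\cK|_S)
\end{equation}
is equivariant.

It remains to extend the action over the origin. By rescaling, $j^*\cK$ is the pull-back of $\cK|_S$ under $a\mapsto[a]$. Rescaling also shows that the preimages of the balls $\{\|a\|<t\}$ include into $M$ as homotopy equivalences. Hence $i^*\cK\simeq R\Gamma(X(\C),\Lambda)$, and the gluing map $i^*\cK\to i^*Rj_*j^*\cK$ is \eqref{eq:glue}. All three gluing data are equivariant, so the Galois group acts on $\cK$. The global sections of $\cK$ agree with its stalk at $0$, where the action is the \'etale one. \qed

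\subsection{Proof of Corollary~\ref{cor:chi}}

We have $\cK=\prod_dRh_{d*}\Z/m$. The factors are cut out by the idempotents $e_d\in H^0(X_{\Qb},\Z/m)$, which the Galois group permutes through its action on $\boldsymbol{\mu}_n$. If $\gcd(n,d)=\gcd(n,d')$, the two corresponding roots of unity have the same order. So some Galois element carries $e_d$ to $e_{d'}$, and it induces an equivalence between the two factors.

The fibres are projective varieties, hence finite complexes, and the stalks are their cochain algebras. Their integral cohomology groups are determined by the groups with coefficients in all $\Z/m$. Their $p$-profinite homotopy types are determined by the $\overline{\F}_p$-cochain algebras \cite[\S2.6]{DAG}. \qed

\subsection{Other groups and other bases}

\begin{prop}\label{prop:general}
Let $Y$ be a smooth connected complex projective variety, and $G$ a split connected reductive group over $\Q$. Theorem~\ref{thm:main} holds for $X'=\operatorname{Hom}(\pi_1(Y),G)/\!/G$ and its Hitchin map $h'$.
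\end{prop}

\begin{proof}
The proof of Theorem~\ref{thm:main} used only three facts: $h$ is proper, it is $\R_{>0}$-equivariant, and Proposition~\ref{prop:tropical} holds. The first two hold for $h'$ by \cite{Sim94}. We reduce the third to the case of curves.

The invariant polynomials on the Lie algebra of $G$ are generated by traces of powers in finitely many representations defined over $\Q$. An element of a finite-dimensional space of symmetric differentials on $Y$ is determined by its pull-backs to finitely many fixed curves of genus at least $2$. These representations and curves give $\Q$-morphisms $f_j\colon X'\to X_j$, where the $X_j$ are spaces of the kind treated above, with Hitchin maps $h_j$. By construction, $h'$ and $(h_j\circ f_j)_j$ are continuous equivariant functions of each other.

Applying Proposition~\ref{prop:tropical} to the $X_j$ shows that $\epsilon_i\cdot h'(x_i)$ converges, with a limit depending only on $\nu$. If this limit is $0$, then $\nu\leq0$ on the subring generated by the rings $f_j^*\Q[X_j]$. The morphism $(f_j)$ is proper because $h'$ is, hence finite. By integrality, $\nu\leq0$ on $\Q[X']$.
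\end{proof}

The same argument applies to a compact orbifold curve, using a finite cover of genus at least $2$. This includes the $\widetilde E_6$ space of \cite{ES}, whose points are local systems on the sphere with three orbifold points of order $3$.

\section{Weights of the Hitchin fibres and proof of Theorem~\ref{thm:weights}}\label{sec:weights}

From now on $\gcd(n,d)=1$. We write $M$ and $h$ for $M_d$ and $h_d$, and put $M_a=h^{-1}(a)$ and $\cK=Rh_*\Q$. The variety $M$ is smooth, connected and symplectic, of dimension $2N$. The map $h$ is projective, with connected fibres of dimension $N$. The variety $X_d$ is also smooth.

Pass to the limit over $m=\ell^r$ in Theorem~\ref{thm:main} and invert $\ell$. We get an action of $\Gal(\Qb/\Q(\zeta_n))$ on $\cK\otimes\Q_\ell$ which preserves cup products. It acts by automorphisms in the derived category. So it preserves the perverse truncations, the sheaves $\cP_k$, and their decompositions by strict support. We omit $\otimes\Q_\ell$ when speaking of the action.

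\subsection{Rationality of the weights}

For $a\neq0$, apply \eqref{eq:key} to $K=\{[a]\}$. The finite-dimensional space $H^*(M_a,\Q)$ is then a quotient of the cohomology of a single tube, for the smooth part of $X$ where $\zeta$ is primitive. The quotient map is rational, and it is equivariant after tensoring with $\Q_\ell$. For $a=0$ we have $H^*(M_0)=H^*(X_d)$. Consequently:
\begin{equation}\label{eq:rational}
\text{the conclusions of Lemma~\ref{lem:tube} hold for $H^*(M_a,\Q)$, for every $a\in\cH$.}
\end{equation}
They pass to rational Galois-stable subquotients.

We need one global fact: $H^2(X_d,\Q)$ is pure of weight $4$. Indeed, by \cite{Mar} it is spanned by products of two classes of degree $1$ and by one K\"unneth component of the second Chern class of the universal bundle. All of these have weight $4$ \cite{HRV,She}. Fix an ample class $\omega\in H^2(M,\Q)$. By Lemma~\ref{lem:tube}, there is an open subgroup $\Gamma$ such that
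\begin{equation}\label{eq:omega}
\sigma\omega=\chi(\sigma)^{-2}\omega\qquad(\sigma\in\Gamma).
\end{equation}
Weights can be read off from a power of Frobenius, so we may work inside $\Gamma$.

\subsection{The smooth fibres}

Let $b\in\cH$ have smooth spectral curve, so that $M_b$ is a compact torus of real dimension $2N$. By \eqref{eq:rational}, the $2N$ weights of $H^1(M_b)$ are at most $2$. Their sum is the weight of $\wedge^{2N}H^1(M_b)$. This line is spanned by $\omega^N$, so the sum is $4N$. Hence $H^1(M_b)$ is pure of weight $2$.

By \eqref{eq:rational} again, an open subgroup acts on $H^1(M_b)$ by $\chi^{-1}$, and so on $H^k(M_b)=\wedge^kH^1(M_b)$ by $\chi^{-k}$. The locus of such $b$ is connected, and the action commutes with parallel transport. This proves part 2 of the theorem.

\begin{remark}
One can take the whole of $\Gal(\Qb/\Q(\zeta_n))$ here by using \cite[Theorem~1.3]{HS2}. That theorem provides trace functions which tend to infinity along the fibres over a ball of directions, and whose arguments give a basis of $H^1$ of these fibres. Their Kummer classes are Galois invariant in $H^1(-,\Z_\ell(1))$. We do not need this refinement.
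\end{remark}

\subsection{The supports}

By the decomposition theorem and relative hard Lefschetz \cite{BBD,Sai},
\[
\cK\cong\bigoplus_k\cP_k[-k-N],\qquad\omega^{N-k}\colon\cP_k\xrightarrow{\ \sim\ }\cP_{2N-k}\quad(k\leq N),
\]
and each $\cP_k$ is a sum of intersection complexes. Fix an irreducible subvariety $Z\subset\cH$ of codimension $c$ which is the support of some summand. Let $a$ be a general point of $Z$. The part of $\cP_k$ with strict support $Z$ is the intersection complex of a local system. Let $L_k$ be the fibre of that local system at $a$.

The space $L_k$ is a rational Galois-stable summand of $\Gr^P_kH^{k+c}(M_a)$. Since $\dim M_a=N$, it vanishes for $k+c>2N$. By hard Lefschetz,
\begin{equation}\label{eq:range}
L_k=0\quad\text{unless}\quad c\leq k\leq 2N-c .
\end{equation}
In particular $\cP_0=\Q[N]$. It follows that, for any point $a'\in\cH$, the group $H^1(M_{a'})$ is the stalk at $a'$ of the cohomology sheaf of $\cP_1$ in degree $-N$. This stalk injects equivariantly into $H^1(M_b)$ for a nearby general $b$. Therefore
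\begin{equation}\label{eq:H1}
H^1(M_{a'})\text{ is pure of weight $2$ for every $a'\in\cH$.}
\end{equation}

Cup product with $H^1(M_a)$ acts on $\cK$ over a small neighbourhood of $a$, and so maps $L_k$ to $L_{k+1}$. The next lemma is a form of Ng\^o's freeness theorem \cite[\S7.4]{Ngo}.

\begin{lemma}\label{lem:free}
For $j\geq0$, the cup product $H^1(M_a)^{\otimes j}\otimes L_c\to L_{c+j}$ is surjective.
\end{lemma}

\begin{proof}
Let $\Sigma_a$ be the spectral curve and $J=\Pic^0(\Sigma_a)$. The connected commutative group $J$ acts on $M_a$ by tensor product. Its Lie algebra is $T^*_a\cH$, and it acts by the Hamiltonian vector fields of $h$; see \cite{dCHeM}. So the orbit of $x\in M_a$ has dimension $\operatorname{rank}dh_x$.

Since $a$ is general in $Z$, generic smoothness gives $\operatorname{im}dh_x\supset T_aZ$ for all $x\in M_a$. Hence a closed orbit is an abelian variety $B$ of dimension at least $e=N-c$. The class $\omega$ is ample on $B$, and $H_1(J,\Q)\to H_1(B,\Q)$ is surjective. So we can choose $\gamma_1,\dots,\gamma_{2e}\in H_1(J,\Z)=H^1(\Sigma_a,\Z)$ such that the matrix $(\omega(\gamma_r,\gamma_s))$ is invertible.

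The classes $\gamma_r$ extend to the family of spectral curves over a small ball $U$ around $a$. Tensoring by the flat line bundles $\exp(2\pi\sqrt{-1}\,t\gamma_r)$, $t\in\R/\Z$, defines commuting circle actions on $h^{-1}(U)$ over $U$. Pull-back by the $r$-th action is an algebra map $\cK|_U\to\cK|_U\otimes H^*(S^1)$. Its second component is a derivation $\iota_r\colon\cK|_U\to\cK|_U[-1]$. The $\iota_r$ anticommute and have square zero.

Put $\alpha_r=\iota_r\omega\in H^1(h^{-1}(U))=H^1(M_a)$. The anticommutator of $\iota_s$ with cup product by $\alpha_r$ is the constant $\iota_s\iota_r\omega$. Evaluating it at a point of $B$ shows that it equals $\pm\omega(\gamma_r,\gamma_s)$, with a fixed sign. After a linear change of the $\iota_s$, we therefore have the Clifford relations
\[
\iota_s\alpha_r+\alpha_r\iota_s=\delta_{rs}.
\]

These operators act on $L=\bigoplus_kL_k$, with $\alpha_r$ of degree $1$ and $\iota_s$ of degree $-1$. As for any Clifford module,
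\[
L=\wedge(\alpha_1,\dots,\alpha_{2e})\otimes L^0,\qquad L^0=\bigcap_s\ker\iota_s .
\]
If $L^0$ has a nonzero element of degree $k$, then \eqref{eq:range} gives $k\geq c$ and $k+2e\leq2N-c$. So $k=c$.
\end{proof}

\subsection{Positivity}

\begin{lemma}\label{lem:pure}
The Galois module $L_c$ is pure of weight $2c$.
\end{lemma}

\begin{proof}
By Verdier duality, $\operatorname{Hom}(\cK,\Q[-2N])$ is dual to $H_c^{4N}(M,\Q)$. So it is a line, spanned by the trace map $\tr$ of integration along the fibres. Each $\sigma\in\Gamma$ thus multiplies $\tr$ by a scalar. Since $\tr(\omega^N)$ is a nonzero constant, \eqref{eq:omega} gives $\tr\circ\,\sigma=\chi(\sigma)^{-2N}\tr$.

The pairing $\tr(\omega^{N-c}xy)$ induces a pairing of $\cP_c$ with itself, and hence a rational bilinear form $Q$ on $L_c$. It satisfies
\begin{equation}\label{eq:Q}
Q(\sigma x,\sigma y)=\chi(\sigma)^{-2c}Q(x,y)\qquad(\sigma\in\Gamma).
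\end{equation}

Now consider the Hodge structures coming from the complex structure of $M$. By \eqref{eq:range}, all of $L_c$ is primitive. The relative Hodge--Riemann relations \cite[Th\'eor\`eme~5.3.1]{Sai} say that $\pm Q$ polarizes $L_c$. Up to a Tate twist, $L_c$ is isomorphic to $L_{2N-c}$, which is a subquotient of $H^{2N}(M_a)$. That group is dual to the span of the irreducible components of $M_a$, so it has type $(N,N)$. Hence $L_c$ has type $(c,c)$, and $Q$ is \emph{definite}.

By \eqref{eq:Q}, two Frobenius weight spaces of $L_c\otimes\Q_\ell$ are orthogonal unless their weights add up to $4c$. So $W_{2c-1}L_c$ is isotropic. By \eqref{eq:rational} this subspace is defined over $\Q$, so it is zero. Since $Q$ is nondegenerate, there are no weights above $2c$ either.
\end{proof}

\subsection{End of the proof}

By \eqref{eq:H1} and Lemmas~\ref{lem:free} and~\ref{lem:pure}, the module $L_k$ is pure of weight $2c+2(k-c)=2k$. An endomorphism of an intersection complex is determined by its action on a general stalk, and there are finitely many supports. Hence, for almost all primes, Frobenius acts on $\cP_k$ with eigenvalues of weight $2k$.

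For any $a\in\cH$, the space $\Gr^P_kH^*(M_a)$ is the total stalk cohomology of $\cP_k$ at $a$. It is therefore pure of weight $2k$. Thus $P_k=W_{2k}=W_{2k+1}$ on $H^*(M_a)$. \qed

\section{Torsion coefficients and proof of Theorem~\ref{thm:torsion}}\label{sec:torsion}

Fix a point $y\in C$. The universal projective bundle at $y$ is a $\PGL_n$-bundle on $M$. Under $\psi$ it corresponds, as a topological bundle, to the torsor $R_d\to X_d$, where $R_d\subset R$ lies over $X_d$. Indeed, both parametrize projective frames at $y$. Let $\alpha\in H^2(M,\Z/n)$ be the obstruction to lifting it to $\mathrm{SL}_n$. We show that $\alpha$ modulo $p$ has the required properties.

\emph{The Dolbeault side.} Take a smooth spectral curve $\Sigma_b$ which is unramified over $y$. Then $M_b$ is a component of $\Pic(\Sigma_b)$. Let $\mathcal U$ be a Poincar\'e line bundle on $\Sigma_b\times M_b$. On $M_b$ our bundle is the projectivization of
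\[
\mathcal E=\bigoplus_{r=1}^n\mathcal U|_{\{y_r\}\times M_b},
\]
where $y_1,\dots,y_n$ are the points of $\Sigma_b$ over $y$. Since $\Sigma_b$ is connected, the summands have the same first Chern class. Hence $\alpha|_{M_b}=\pm c_1(\mathcal E)=0$ modulo $n$. With coefficients in any field, $P_1H^2(M)$ is the kernel of restriction to a general fibre \cite{dCM}. So $\alpha$ modulo $p$ lies in $P_1$.

\emph{The Betti side.} Let $\zeta=e^{2\pi\sqrt{-1}d/n}$, and let $A,B$ be clock and shift matrices with $[A,B]=\zeta$. Consider
\[
\mathbb G_m^2\to R_d,\qquad(s,t)\mapsto(sA,tB,1,\dots,1).
\]
Conjugation by $A$ multiplies $t$ by $\zeta$, and conjugation by $B$ multiplies $s$ by $\zeta^{-1}$. So the map descends to a morphism $f\colon T=\mathbb G_m^2/\boldsymbol{\mu}_n^2\to X_d$. The pulled-back $\PGL_n$-bundle is flat. Its holonomies along two generators of $\pi_1(T)$ are powers of $A$ and of $B$ with exponents prime to $n$. The commutator of these matrices is a primitive $n$-th root of unity. Hence $f^*\alpha$ evaluates to a generator of $\Z/n$ on the compact torus $(S^1)^2\subset T$.

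Suppose that $\alpha$ modulo $p$ extended to a compactification of $X_d$. After blowing up boundary points of $(\mathbb P^1)^2\supset T$, the map $f$ extends to a morphism from a smooth rational surface $\overline T$ to that compactification. Then $f^*\alpha$ modulo $p$ extends to $\overline T$. But $H^2(\overline T,\F_p)$ is spanned by classes of boundary curves, and these restrict to zero on $T$. This is a contradiction.

Finally, $W_2H^2(X_d,\F_p)$ is the image of the cohomology of a smooth compactification, so it does not contain this class. \qed

\end{document}
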